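# Dirichlet's theorem in every dimension: spherical Fourier sums of bounded functions of bounded variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spherical partial sums of the Fourier series or Fourier integral of a bounded function of bounded variation in $d$ variables converge to the mean of its two one-sided values, outside a set of $(d-1)$-dimensional Hausdorff measure zero. For $d=1$ this is the theorem of Dirichlet and Jordan. No regularity of the jump set is assumed. On the torus the size of the exceptional set is optimal, and boundedness cannot be dropped when $d\ge3$.

## 1. Introduction

Dirichlet [8] proved that the Fourier series of a bounded, piecewise monotone function converges everywhere to $\frac12(f(x+)+f(x-))$. Jordan [11] extended this to functions of bounded variation.

Let $X$ be $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ or $\mathbb R^d$. Functions on $\mathbb T^d$ are regarded as periodic functions on $\mathbb R^d$. Write $m(D)$ for the Fourier multiplier with symbol $m(\xi)$, and set
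$$S_Rf=\mathbf 1_{[0,R]}(|D|)f,\qquad S_*f=\sup_{R>0}|S_Rf|.$$
Thus $S_Rf(x)=\sum_{|n|\le R}\hat f(n)e^{in\cdot x}$ on the torus.

A real function $f\in L^1(X)$ belongs to $BV(X)$ if $\nabla f$ is a finite measure. We denote its total mass by $V(f)$, and put $\operatorname{Per}(E)=V(\mathbf 1_E)$. Call $x$ *regular* if there are a unit vector $e$ and numbers $f^\pm(x)$, possibly equal, such that
$$f(x+ry)\longrightarrow f^+(x)\mathbf 1_{\{y\cdot e>0\}}+f^-(x)\mathbf 1_{\{y\cdot e<0\}}\quad\text{in }L^1_{\rm loc}(dy)\text{ as }r\downarrow0 .$$
By the Federer–Vol'pert theorem [1, Theorem 3.78], $\mathcal H^{d-1}$-almost every point is regular. Since $\mathcal H^0$ is counting measure, "$\mathcal H^{d-1}$-almost everywhere" is the counterpart of Dirichlet's "everywhere".

### Previous results

In one variable, Jordan's hypothesis has been relaxed to generalized variations, notably by Waterman [19]. There is a parallel theory for rectangular sums, based on coordinate-dependent variations; see [10].

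Spherical sums can focus the oscillation created by a jump. For the indicator of a ball they diverge at the centre if $d\ge3$ [15]. On $\mathbb T^d$ with $d\ge5$ they also diverge at a dense set of points (Kuratsubo's phenomenon; see [12]). The best positive results known to me are these.

* **Structured singularities.** Pinsky and Taylor [16] and Brandolini and Colzani [2] treat piecewise smooth functions. Taylor [18] treats functions that are smooth along a smooth foliation and of bounded variation across it, under geometric conditions on the foliation.
* **General $BV$ functions in the plane.** Colzani [5] proved a two-dimensional Dirichlet theorem. His theorem for functions with $\alpha$ integrable derivatives and kernels decaying like $|y|^{-\beta}$ requires $\alpha+\beta>d$. Here $\alpha=1$ and $\beta=(d+1)/2$, so it requires $d\le2$.
* **Sobolev functions.** Carbery and Soria [3], Montini [14], and Colzani and Volpi [7] bound the divergence set of a function with $s$ derivatives in $L^p$. The dimension bound is at best $d-sp$. A jump along a hypersurface forces $sp\le1$, so these bounds allow divergence on the entire jump set.

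### New results

Call a Borel measure $\nu$ on $\mathbb R^d$ *admissible* if $\nu(B(x,r))\le r^{d-1}$ for all balls. In statements about $\mathbb T^d$ we also require that $\nu$ be supported in $[-\pi,\pi]^d$.

**Theorem 1.** *Let $d\ge1$ and $f\in BV(X)\cap L^\infty(X)$. Then*
$$\lim_{R\to\infty}S_Rf(x)=\frac{f^+(x)+f^-(x)}2\qquad\text{for }\mathcal H^{d-1}\text{-almost every }x. \tag{1}$$
*Moreover, if $d\ge2$, then for every admissible $\nu$,*
$$\int\big(S_*f-C_d\|f\|_\infty\big)_+^2\,d\nu\le C_d\|f\|_\infty V(f). \tag{2}$$

In particular, for every set $E\subset\mathbb T^d$ of finite perimeter, $S_R\mathbf 1_E\to\frac12$ at $\mathcal H^{d-1}$-almost every point of the reduced boundary.

To my knowledge (1) is new for every $d\ge3$, even for indicators of Lipschitz domains. The case $d=1$ is the Dirichlet–Jordan theorem, and **we assume $d\ge2$ from now on.**

Inequality (2) also reaches beyond $BV$. By the coarea formula, $V(f)=\int\operatorname{Per}\{f>s\}\,ds$. It is enough that the square root of this integrand be integrable, which permits singularities such as $x_1\sin(1/x_1)$.

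**Corollary 2.** *Let $f$ be a bounded real Borel function on $\mathbb T^d$ with $\int_{\mathbb R}(\operatorname{Per}\{f>s\})^{1/2}ds<\infty$. Then, for $\mathcal H^{d-1}$-almost every $x$, the limits $\lim_{R\to\infty}S_Rf(x)$ and $\lim_{r\to0}|B(x,r)|^{-1}\int_{B(x,r)}f$ exist and are equal.*

**Theorem 3 (sharpness).**

*(a) If $E\subset\mathbb T^d$ and $\mathcal H^{d-1}(E)=0$, there is a set $A$ of finite perimeter such that $S_R\mathbf 1_A(x)$ diverges at every $x\in E$.*

*(b) If $d\ge3$, there is $f\in W^{1,1}(\mathbb T^d)$ with $S_*f=\infty$ on a set of positive Lebesgue measure.*

Thus a subset of $\mathbb T^d$ lies in the divergence set of some bounded $BV$ function if and only if it is $\mathcal H^{d-1}$-null.

### Method

Following [16], we express $S_R$ through the wave group. Weighted restriction estimates have been used for the localization problem in [4, 6]. We use the estimate of Du and Zhang [9] to control one dyadic frequency scale.

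The main difficulty is that a jump contributes equally at every scale, so these bounds cannot be summed. Proposition 6 replaces the local variation by De Giorgi's *excess*
$$\mathcal E(v,B)=\int_B|\nabla v|-\Big|\int_B\nabla v\Big|.$$
On a ball $B$, the excess vanishes exactly when $v$ is a monotone function of one linear coordinate, which is Dirichlet's case. Along the heat flow, the excesses at different scales are bounded by a telescoping sum.

**Notation.** We write $x=(x',x_d)$ and $\kappa=1/(d+2)$. Implicit constants depend only on $d$, on fixed cutoff functions, and on $N$ where it appears. Bounds $O(L^{-N})$ hold for every $N$.

## 2. Waves and admissible measures

We use the following case of [9, Corollary 1.7], taking $n=\alpha=d$ there and noting that $1-\kappa>d/(d+1)$.

**Theorem (Du–Zhang).** *Let $L\ge1$. Let $\Sigma$ be a union of lattice unit cubes in $B(0,L)\subset\mathbb R^{d+1}$, with at most $\gamma r^d$ of the cubes in any ball of radius $r\ge1$. If $\hat g$ is supported in the unit ball of $\mathbb R^d$, then*
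$$\iint_\Sigma|e^{it|D|^2}g(x)|^2\,dx\,dt\lesssim\gamma^{2/(d+1)}L^{1-\kappa}\|g\|_2^2 .$$

Fix a Schwartz function $\omega$ on $\mathbb R^d$ with $|\omega|\ge1$ on $[-\pi,\pi]^d$ and with $\hat\omega$ supported in the unit ball.

**Lemma 4.** *Let $\nu$ be admissible and $G\in L^2(\mathbb R^d)$.*

*(a) If $L\ge1$, $|\tau|\le10$, and $\hat G$ is supported where $\big||\xi|-\tau\big|\le2/L$, then $\|G\|_{L^2(\nu)}^2\lesssim L^{-\kappa}\|G\|_2^2$.*

*(b) If $\hat G$ is supported in a ball of radius $\theta$, then $\|G\|_{L^2(\nu)}^2\lesssim\theta\|G\|_2^2$.*

*Proof.* (b) The reproducing formula and Cauchy–Schwarz give $|G|^2\lesssim|G|^2*\theta^d(1+\theta|\cdot|)^{-d-1}$. The convolution of this weight with $\nu$ is $O(\theta)$.

(a) We first pass to a weighted form of the Du–Zhang estimate, as in [9, Theorem 2.3]. Let $g$ be as in that estimate, $u=e^{it|D|^2}g$, and $\mu=\nu\times dt$. As in (b), every unit cube $Q\subset\mathbb R^{d+1}$ satisfies
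$$\sup_Q|u|^2\lesssim\int_Q|u|^2*(1+|\cdot|)^{-d-2}.$$
We have $\mu(Q)\lesssim1$, and the cubes with $\mu(Q)\approx2^{-m}$ satisfy the counting hypothesis with $\gamma\lesssim2^m$. Apply the theorem to the translates of $u$. Since $\sum_{m\ge0}2^{-m}2^{2m/(d+1)}<\infty$, we get
$$\int_{-L}^L\int_{Q'}|e^{it|D|^2}g|^2\,d\nu\,dt\lesssim L^{1-\kappa}\|g\|_2^2 \tag{3}$$
for every cube $Q'\subset\mathbb R^d$ of side $L$. By a fixed dilation, (3) also holds when $\hat g$ is supported in $B(0,20)$.

For $z\in\mathbb Z^d$ put $G_z(x)=\omega(x/L-z)G(x)$. Its spectrum lies in $\big||\xi|-\tau\big|\le3/L$. With $T=L/100$, the function $\frac1{2T}\int_{-T}^Te^{it(|\xi|^2-\tau^2)}dt$ is at least $1/2$ on this spectrum. Therefore
$$G_z=\frac1{2T}\int_{-T}^Te^{-it\tau^2}e^{it|D|^2}g_z\,dt,$$
where $g_z$ has the same spectrum and $\|g_z\|_2\le2\|G_z\|_2$. Cauchy–Schwarz and (3) give
$$\int_{Lz+[0,L]^d}|G|^2d\nu\lesssim L^{-\kappa}\|G_z\|_2^2.$$
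Now sum over $z$. ∎

For a given $L\ge1$ define
$$\mathcal WF=\frac1L\int_{-L}^L|e^{it|D|}F|\,dt,\qquad \mathcal GF=\Big(\frac1L\int_{-L}^L|e^{it|D|}F|^2dt\Big)^{1/2}.$$
Then $\mathcal WF\le\sqrt2\,\mathcal GF$.

**Lemma 5.** *Let $\nu$ be admissible.*

*(a) If $F\in L^2(\mathbb R^d)$ has spectrum in $|\xi|\le8$, then $\|\mathcal GF\|_{L^2(\nu)}^2\lesssim L^{-\kappa}\|F\|_2^2$.*

*(b) If the spectrum also lies in $\{|\xi'|\le2\theta,\ \xi_d\ge0\}$, where $\theta\ge1/L$, then $\|\mathcal GF\|_{L^2(\nu)}^2\lesssim\theta\|F\|_2^2$.*

*(c) If $k\ge0$ and $g$ is a trigonometric polynomial on $\mathbb T^d$ with spectrum in $|n|\le2^{k+2}$, then*
$$\int\!\!\int_{-1}^1|e^{it|D|}g|^2\,dt\,d\nu\lesssim2^{k(1-\kappa)}\|g\|_{L^2(\mathbb T^d)}^2 .$$

*Proof.* Choose a Schwartz function $\psi$ on $\mathbb R$ with $|\psi|\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. Put $F_\tau=\hat\psi(L(\tau-|D|))F$. Plancherel's theorem, applied in $t$ to $\psi(t/L)e^{it|D|}F(x)$ and in $x$ to $F_\tau$, gives
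$$(\mathcal GF)^2\lesssim L\int|F_\tau|^2d\tau,\qquad L\int\|F_\tau\|_2^2\,d\tau\lesssim\|F\|_2^2 .$$
Lemma 4(a) applied to $F_\tau$ proves (a). In case (b) the spectrum of $F_\tau$ lies in a ball of radius $O(\theta)$, so Lemma 4(b) applies.

For (c), use the same two inequalities on the torus with $L=1$. The function $\omega g_\tau$ has spectrum in $\big||\xi|-\tau\big|\le2$. Lemma 4(a) with $L=2^k$, rescaled by $2^k$, gives
$$\|g_\tau\|^2_{L^2(\nu)}\le\|\omega g_\tau\|^2_{L^2(\nu)}\lesssim2^{k(1-\kappa)}\|g_\tau\|^2_{L^2(\mathbb T^d)}.$$
Integrate in $\tau$. ∎

## 3. The excess controls focusing

Fix a real radial $\varphi\in C_c^\infty(B(0,1))$ equal to $1$ on $|\xi|\le1/2$. Put
$$\beta(\xi)=\varphi(\xi/4)-\varphi(\xi),\qquad b(\xi)=e^{|\xi|^2}\beta(\xi).$$
Both functions are supported in $1/2\le|\xi|\le4$.

**Proposition 6.** *Let $c=\kappa/20$. If $v\in C^\infty(\mathbb R^d)$ is real, $|v|\le1$, $|\nabla v|\le1$, $L\ge1$, and $\nu$ is admissible, then*
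$$\int_{B(0,L)}\Big(\mathcal W(b(D)v)-\frac CL\Big)_+^2d\nu\le CL^{-c}\,\mathcal E\big(v,B(0,3dL)\big).$$

*Proof.* For bounded $L$ the left side vanishes if $C$ is large, so assume that $L$ is large. We may assume that $\nu$ is carried by $B(0,L)$. All bounds for $\mathcal W$ below are asserted on this ball.

Write $\mathcal E$ for the excess in the statement, and let $Q_L=[-3L,3L]^d$. Rotate so that $\int_{B(0,3dL)}\nabla v$ is a nonnegative multiple of the last basis vector $e_d$. Put
$$\varepsilon=|\nabla v|-\partial_dv\in[0,2].$$
Then, for every segment $\ell$ parallel to $e_d$,
$$\int_{Q_L}\varepsilon\le\mathcal E,\qquad|\nabla'v|^2\le2\varepsilon|\nabla v|,\qquad\int_\ell|\nabla v|\le2+\int_\ell\varepsilon . \tag{4}$$

**Step 1: angular decomposition.** Choose powers of two $\theta_0\in[L^{-1/2},2L^{-1/2})$ and $\theta_1\in[L^{-\kappa/4},2L^{-\kappa/4})$. Since $L$ is large, $\theta_0<\theta_1\le1/10$. Let $\zeta(\xi')=\varphi(\xi',0)$. Split $b$ into

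* the *wide* piece $b\,(1-\zeta(\xi'/\theta_1))$;
* the *narrow* piece $b\,\zeta(\xi'/\theta_0)$;
* the *intermediate* pieces $b\,(\zeta(\xi'/\theta)-\zeta(2\xi'/\theta))$, for dyadic $\theta\in(\theta_0,\theta_1]$.

Each piece other than the wide one has two smooth components, one in $\xi_d>0.4$ and one in $\xi_d<-0.4$. Since $v$ is real, complex conjugation and $t\mapsto-t$ show that the two components give the same $\mathcal W$. We consider only the first.

Call $a$ a *$\theta$-symbol* if $\eta\mapsto a(\theta\eta',\eta_d)$ is supported in $\{|\eta'|\le2,\ 1/4\le\eta_d\le5\}$ and each of its derivatives is bounded independently of $\theta$ and $L$. In these coordinates
$$|\xi|=\eta_d+\theta^2\,\frac{|\eta'|^2}{|\xi|+\eta_d},$$
and the fraction has uniformly bounded derivatives. Integration by parts shows that the kernel $K_t$ of $e^{it|D|}a(D)$ satisfies
$$|K_t(x)|\lesssim\theta^{d-1}\Big(1+\frac{\theta|x'|+|x_d+t|}{1+|t|\theta^2}\Big)^{-N}. \tag{5}$$

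For $\theta_0\le\theta\le\theta_1$ set
$$\rho=L\theta^{4/5},\qquad h=L\theta^{6/5},\qquad\lambda=\rho/h=\theta^{-2/5},$$
$$w(x')=\theta^{d-1}(1+\theta|x'|)^{-d},\qquad\Omega(x)=w(x')(1+|x_d|)^{-2}.$$
Then $|K_0|\lesssim\Omega$ and $\int w\lesssim1$. Both $\theta\rho$ and $h$ exceed $L\theta^2\ge1$ by a factor at least $\theta_1^{-1/5}$, which is comparable to a fixed positive power of $L$. So for $|t|\le L$, (5) gives
$$\|K_t\|_1\lesssim L^d,\qquad\int_{\{|x'|>\rho\}\cup\{|x_d+t|>h\}}|K_t|=O(L^{-N}). \tag{6}$$

**Step 2: the wide piece.** If $a$ is this piece, then $a(D)v=\sum_{l<d}a_l(D)\partial_lv$, where $a_l=a\,\xi_l/(i|\xi'|^2)$ and $|\partial^\alpha a_l|\lesssim_\alpha\theta_1^{-1-|\alpha|}$.

For $|t|\le L$ and $|x|\ge2L$, nonstationary phase bounds the kernel of $e^{it|D|}a_l(D)$ by $O(\theta_1^{-1}(\theta_1|x|)^{-N})$. We may therefore replace $\partial_lv$ by $\mathbf 1_{Q_L}\partial_lv$, with error $O(L^{-N})$. Lemma 5(a) and (4) give
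$$\mathcal W(a(D)v)\le O(L^{-N})+G,\qquad\|G\|^2_{L^2(\nu)}\lesssim L^{-\kappa}\theta_1^{-2}\int_{Q_L}|\nabla'v|^2\lesssim L^{-\kappa/2}\mathcal E. \tag{7}$$

**Step 3: the narrow piece.** Let $a$ be this piece and $\theta=\theta_0$. Then $a/(i\xi_d)$ is a $\theta$-symbol. Since $L\theta^2\le4$, its wave kernel is $O(\Omega(x+te_d))$ for $|t|\le L$. Apply this kernel to $\partial_dv$, discard the complement of $Q_L$ using (6), and integrate in $t$. By the last inequality in (4),
$$\mathcal W(a(D)v)(x)\lesssim L^{-N}+\frac1L\int_{Q_L}w(x'-y')|\nabla v(y)|\,dy\lesssim\frac1L+G(x),$$
where now $G(x)=L^{-1}\int_{Q_L}w(x'-y')\varepsilon(y)\,dy\lesssim1$.

Cover $B(0,L)$ by a grid of cubes of side $1/\theta$. Each has $\nu$-measure $O(\theta^{1-d})$, and there are $O(L\theta)$ in each vertical column. Hence $\int w(x'-y')\,d\nu(x)\lesssim L\theta$, and
$$\|G\|_{L^2(\nu)}^2\lesssim\int G\,d\nu\lesssim\theta_0\,\mathcal E. \tag{8}$$

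**Step 4: reduction of an intermediate piece to boxes.** Let $a$ be the piece at angle $\theta$, and let $F=a(D)v$. Then $|F|\lesssim1$. Since $|\xi'|\ge\theta/4$ on the support of $a$, there are $\theta$-symbols $a_1,\dots,a_d$ with
$$F=a_d(D)\partial_dv=\theta^{-1}\sum_{l<d}a_l(D)\partial_lv .$$

Tile $\mathbb R^d$ by a grid of boxes $Y=P\times I$, where $P\subset\mathbb R^{d-1}$ is a cube of side $\rho$ and $I$ is an interval of length $h$. Let $Y^*=3P\times3I$, the dilates being concentric, and put
$$H_Y=\min\Big\{\Omega*(\mathbf 1_{Y^*}|\nabla v|),\ \theta^{-1}\Omega*(\mathbf 1_{Y^*}|\nabla'v|)\Big\}.$$
By (6) with $t=0$, we have $|F|\le CH_Y+O(L^{-N})$ on $Y$. Truncating $F$ on each box, we can write
$$F=\sum_YF_Y+O(L^{-N})$$
uniformly on $\mathbb R^d$, where $F_Y$ vanishes off $Y$ and $|F_Y|\lesssim\min(1,H_Y)$.

Let $\tilde a$ be a $\theta$-symbol equal to $1$ on the support of $a$. For $|t|\le L$, (6) gives
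$$|e^{it|D|}F(x)|\le\sum_Y\mathbf 1_{Y^*}(x+te_d)\,\big|e^{it|D|}\tilde a(D)F_Y(x)\big|+O(L^{-N}).$$
For $x\in B(0,L)$, a box contributes only if $3P$ meets $\{|x'|\le L\}$ and $3I$ meets $[-2L,2L]$. All sums below are restricted to such $P$ and $I$. There are $O(L/h)$ such intervals $I$, and $3P\times5I\subset Q_L$.

Each box contributes during a time interval of length at most $3h$. By Cauchy–Schwarz in $t$, we have $\mathcal WF\le O(L^{-N})+G_\theta$, where
$$G_\theta(x)=\Big(\frac{3h}L\Big)^{1/2}\sum_P\mathbf 1_{3P}(x')\sum_I\mathcal G\big(\tilde a(D)F_{P\times I}\big)(x).$$
The cubes $3P$ have bounded overlap. Lemma 5(b) therefore yields
$$\|G_\theta\|_{L^2(\nu)}^2\lesssim\frac{h\theta}L\sum_P\Big(\sum_I\|H_{P\times I}\|_2\Big)^2. \tag{9}$$

**Step 5: one box.** Fix $Y=P\times I$. Choose a smooth $\psi:\mathbb R\to[0,1]$, equal to $1$ on $3I$ and supported in $5I$, with $|\psi'|\lesssim1/h$. For $y'\in3P$ define
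$$U(y')=\int\psi(y_d)^2|\nabla v|\,dy_d,\qquad J(y')=\int\psi(y_d)^2\partial_dv\,dy_d,\qquad q(y')=\int_{5I}\varepsilon\,dy_d .$$
Let $\sigma=\sigma_Y$ be the mean of $U$ over $3P$, and let $\mathcal E_Y=\int_{3P}q$. We claim that
$$\|H_Y\|_2^2\lesssim(\lambda^2+\theta^{-2}\sigma_Y)\,\mathcal E_Y. \tag{10}$$
If $\sigma=0$ then $H_Y=0$, so assume $\sigma>0$.

We first bound the variation carried by the lines on which $U$ is much larger than its mean. Clearly $|J|\le U\le J+q$. Integration by parts in $y_d$, (4), and Cauchy–Schwarz give
$$|\nabla'J|=\Big|\int2\psi\psi'\,\nabla'v\,dy_d\Big|\lesssim h^{-1}(Uq)^{1/2}.$$
Let $\Phi(s)=(\sqrt s-\sqrt{2\sigma})^2$ for $s\ge2\sigma$, and $\Phi(s)=0$ otherwise. This function is $C^1$, and $\Phi'(s)=(\Phi(s)/s)^{1/2}\le1$ for $s\ge2\sigma$. Consequently
$$\Phi'(J)\,U^{1/2}\le\Phi(J)^{1/2}+q^{1/2}.$$
By Chebyshev's inequality for $U$, the function $\Phi(J)$ vanishes on at least half of $3P$. The $L^1$ Poincaré inequality on $3P$ gives
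$$\int_{3P}\Phi(J)\lesssim\rho\int_{3P}\Phi'(J)|\nabla'J|\lesssim\lambda\Big(\int_{3P}\Phi(J)\Big)^{1/2}\mathcal E_Y^{1/2}+\lambda\mathcal E_Y .$$
Since $\lambda\ge1$, it follows that $\int_{3P}\Phi(J)\lesssim\lambda^2\mathcal E_Y$.

Let $Z=\{y'\in3P:U>8\sigma\}$. At a point of $Z$, either $q\ge U/2$, or $J\ge U/2>4\sigma$. In the second case $\Phi(J)\gtrsim U$. Thus
$$\int_ZU\lesssim\lambda^2\mathcal E_Y. \tag{11}$$

Now split $Y^*$ into $Y_1=Z\times3I$ and $Y_2=(3P\setminus Z)\times3I$. For $m=1,2$ put
$$A_m=\Omega*(\mathbf 1_{Y_m}|\nabla v|),\qquad B_m=\theta^{-1}\Omega*(\mathbf 1_{Y_m}|\nabla'v|).$$
By (4), $\int_{3I}|\nabla'v|\,dy_d\lesssim(Uq)^{1/2}$. Young's inequality, the bound $|\nabla v|\le1$, and (11) give
$$\|A_1\|_2^2\lesssim\int_ZU\lesssim\lambda^2\mathcal E_Y,\qquad\|B_1\|_1\lesssim\theta^{-1}\int_Z(Uq)^{1/2}\lesssim\theta^{-1}\lambda\,\mathcal E_Y .$$
Off $Z$ we have $U\le8\sigma$. Since $\Omega(x)\le w(x')$, this gives $\|A_2\|_\infty\lesssim\sigma$. Young's inequality $L^2*L^1\subset L^2$ in $x_d$, followed by $L^1*L^2\subset L^2$ in $x'$, gives
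$$\|B_2\|_2^2\lesssim\theta^{-2}\int_{3P\setminus Z}\Big(\int_{3I}|\nabla'v|\,dy_d\Big)^2dy'\lesssim\theta^{-2}\sigma\,\mathcal E_Y .$$
Finally,
$$H_Y=\min(A_1+A_2,\,B_1+B_2)\le A_1+B_2+(A_2B_1)^{1/2}.$$
These four bounds and $\lambda\le\theta^{-1}$ prove (10).

**Step 6: one column.** Fix $P$. Let $\mathcal E_P$ and $M_P$ be the integrals of $\varepsilon$ and $|\nabla v|$ over $3P\times[-3L,3L]$. By (4) and bounded overlap,
$$M_P\le2|3P|+\mathcal E_P,\qquad\sum_I\mathcal E_{P\times I}\le5\mathcal E_P,\qquad\sum_I\sigma_{P\times I}\le\frac{5M_P}{|3P|}.$$
If $\mathcal E_P\le|3P|$, the last sum is at most $15$. Then (10) and Cauchy–Schwarz give
$$\Big(\sum_I\|H_{P\times I}\|_2\Big)^2\lesssim\Big(\frac{\lambda^2L}h+\theta^{-2}\Big)\mathcal E_P. \tag{12}$$
If $\mathcal E_P>|3P|$, then $M_P\le3\mathcal E_P$. The first entry in the definition of $H_Y$ gives $\|H_Y\|_2^2\lesssim\int_{Y^*}|\nabla v|$. The left side of (12) is then $O((L/h)M_P)$, so (12) holds in this case too.

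Since $\sum_P\mathcal E_P\lesssim\mathcal E$, (9) and (12) yield
$$\|G_\theta\|_{L^2(\nu)}^2\lesssim\Big(\theta\lambda^2+\frac h{L\theta}\Big)\mathcal E=2\theta^{1/5}\mathcal E .$$
Summing the norms over dyadic $\theta\le\theta_1$ gives
$$\Big\|\sum_\theta G_\theta\Big\|_{L^2(\nu)}^2\lesssim\theta_1^{1/5}\mathcal E\lesssim L^{-c}\mathcal E.$$
The pointwise errors from all the pieces add up to $O(1/L)$. Together with (7) and (8), this proves the proposition. ∎

## 4. Proofs of Theorem 1 and Corollary 2

By homogeneity assume $\|f\|_\infty=1$. For $k\in\mathbb Z$ and $j\ge1$ put
$$f_k=\beta(2^{-k}D)f,\qquad W_{j,k}=2^{k-j}\int_{|t|\le2^{j-k}}|e^{it|D|}f_k|\,dt,\qquad W_j=\sup_kW_{j,k}.$$
The supremum is over all $k$ if $X=\mathbb R^d$, and over $k\ge j/3$ if $X=\mathbb T^d$.

**Lemma 7.** *For every admissible $\nu$,*
$$\int(W_j-C2^{-j})_+^2\,d\nu\lesssim j\,2^{-cj}\,V(f).$$

*Proof.* Let $p_s$ be the heat kernel on $\mathbb R^d$, with Fourier transform $e^{-s|\xi|^2}$. Put $v_k=p_{4^{-k}}*f$ and $V_k=\|\nabla v_k\|_{L^1(X)}$. Then $V_k$ is nondecreasing in $k$, and $0\le V_k\le V(f)$. Also
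$$f_k=b(2^{-k}D)v_k,\qquad|v_k|\le1,\qquad|\nabla v_k|\le2^k.$$

Let $r=2^{j-k}$ and $z\in\mathbb R^d$. Apply Proposition 6, with $L=2^j$, to $y\mapsto v_k(z+2^{-k}y)$ and the admissible measure $A\mapsto2^{k(d-1)}\nu(z+2^{-k}A)$. Both sides scale by $2^{k(d-1)}$, so
$$\int_{B(z,r)}(W_{j,k}-C2^{-j})_+^2\,d\nu\lesssim2^{-cj}\,\mathcal E\big(v_k,B(z,3dr)\big). \tag{13}$$

We have $v_{k-j}=p_s*v_k$ with $s=r^2-4^{-k}\in[\frac34r^2,r^2]$, and $p_s\gtrsim r^{-d}$ on $B(0,3dr)$. Choose a unit vector $e$ with $e\cdot\nabla v_{k-j}(z)=|\nabla v_{k-j}(z)|$. Since $|\nabla v_k|-e\cdot\nabla v_k\ge0$,
$$\mathcal E\big(v_k,B(z,3dr)\big)\le\int_{B(z,3dr)}\big(|\nabla v_k|-e\cdot\nabla v_k\big)\lesssim r^d\Big(p_s*|\nabla v_k|(z)-|\nabla v_{k-j}(z)|\Big).$$
The last bracket is nonnegative, and its integral over $X$ is $V_k-V_{k-j}$.

If $X=\mathbb R^d$, integrate (13) over all $z$. If $X=\mathbb T^d$ and $k\ge j$, then $r\le1$, and we integrate over $z\in[-3\pi,3\pi]^d$. In both cases
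$$\int(W_{j,k}-C2^{-j})_+^2\,d\nu\lesssim2^{-cj}(V_k-V_{k-j}).$$
By telescoping, $\sum_k(V_k-V_{k-j})\le jV(f)$. This settles the case of $\mathbb R^d$, and the range $k\ge j$ on the torus.

It remains to treat $j/3\le k<j$ on the torus. Since $\beta$ vanishes near the origin, $\|f_k\|_1\lesssim2^{-k}V(f)$. Hence
$$\|f_k\|_2^2\le\|f_k\|_\infty\|f_k\|_1\lesssim2^{-k}V(f).$$
Divide the time interval in $W_{j,k}$ into intervals of length $2$. Apply Lemma 5(c) to $e^{is|D|}f_k$, where $s$ runs through their midpoints. As $e^{is|D|}$ is unitary,
$$\|W_{j,k}\|_{L^2(\nu)}^2\lesssim2^{k(1-\kappa)}\|f_k\|_2^2\lesssim2^{-\kappa k}V(f).$$
The sum over $k\ge j/3$ is $O(2^{-\kappa j/3}V(f))$, and $c<\kappa/3$. ∎

*Proof of Theorem 1.* Lemma 7 and the triangle inequality give
$$\Big\|\Big(\sum_{j\ge1}W_j-C\Big)_+\Big\|_{L^2(\nu)}^2\lesssim V(f). \tag{14}$$
By Frostman's lemma [13, Theorem 8.8], every Borel set of positive $\mathcal H^{d-1}$-measure carries a nonzero admissible measure. Therefore
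$$\sum_jW_j(x)<\infty\quad\text{for }\mathcal H^{d-1}\text{-almost every }x. \tag{15}$$

Choose an even $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and set
$$m_{R,T}(\tau)=\frac1\pi\int\chi(t/T)\,\frac{\sin Rt}t\,e^{it\tau}\,dt .$$
This is the convolution of $\mathbf 1_{[-R,R]}$ with a Schwartz approximate identity at scale $1/T$. Hence, for $\tau\ge0$,
$$|m_{R,T}(\tau)-\mathbf 1_{[0,R]}(\tau)|\lesssim(1+T|\tau-R|)^{-N}. \tag{16}$$
If $2^k\le R<2^{k+1}$, then $S_Rf=\varphi(2^{-k}D)f+S_Rf_k$. The function $\chi(t/T)-\chi(2t/T)$ is supported in $T/4\le|t|\le T$, so
$$\big|(m_{R,2^{j-k}}-m_{R,2^{j-1-k}})(|D|)f_k\big|\lesssim W_{j,k}. \tag{17}$$

On $\mathbb R^d$, (16) and dominated convergence show that $m_{R,T}(|D|)f_k\to S_Rf_k$ pointwise as $T\to\infty$.

On $\mathbb T^d$, we have $|S_Rf|\le1$ for $R<1$. For $R\ge1$ we may assume $R^2\in\mathbb Z+\frac12$ without changing $S_R$. Then $\big||n|-R\big|\gtrsim2^{-k}$ for each of the $O(2^{kd})$ frequencies $n$ of $f_k$. By (16),
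$$S_Rf_k=m_{R,4^k}(|D|)f_k+O(2^{-k}),$$
so (17) is needed only for $j\le3k$.

For an integer $M\ge0$ define
$$A_{R,M}f=\varphi(2^{-k}D)f+m_{R,2^{M-k}}(|D|)f_k.$$
Summing (17), we obtain
$$|S_Rf-A_{R,M}f|\lesssim\sum_{j>M}W_j+\min(1,R^{-1}). \tag{18}$$

The symbol of $A_{R,M}$, evaluated at $2^k\xi$, is $\varphi(\xi)+m_{R/2^k,\,2^M}(|\xi|)\beta(\xi)$. For fixed $M$ these symbols are radial, equal $1$ at the origin, and form a bounded family in $C_c^\infty$. Thus
$$A_{R,M}f(x)=\int\Psi_{R,M}(y)\,f(x+2^{-k}y)\,dy,$$
where $\Psi_{R,M}$ is even, has integral $1$, and is bounded by $C_M(1+|y|)^{-d-1}$. In particular $|A_{R,0}f|\lesssim1$, and (2) follows from (14) and (18).

An even kernel of integral $1$ has integral $\frac12$ over each half-space bounded by a hyperplane through the origin. So at every regular point, $A_{R,M}f(x)\to\frac12(f^+(x)+f^-(x))$ as $R\to\infty$. At a regular point satisfying (15), let first $R\to\infty$ and then $M\to\infty$ in (18). This proves (1). ∎

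*Proof of Corollary 2.* We may assume $0\le f\le1$. Let $E_s=\{f>s\}$, so that $f=\int_0^1\mathbf 1_{E_s}\,ds$. An admissible $\nu$ on the torus is finite and vanishes on $\mathcal H^{d-1}$-null sets. By (2),
$$\int\!\!\int_0^1S_*\mathbf 1_{E_s}\,ds\,d\nu\lesssim\int_0^1\big(1+\operatorname{Per}(E_s)^{1/2}\big)\,ds<\infty .$$
By (1) and Fubini's theorem, $\nu$-almost every $x$ therefore has two properties. First, $s\mapsto S_*\mathbf 1_{E_s}(x)$ is integrable. Second, for almost every $s$, the sums $S_R\mathbf 1_{E_s}(x)$ and the ball averages of $\mathbf 1_{E_s}$ at $x$ converge to the same limit. Dominated convergence in $s$ gives the conclusion at such $x$. Frostman's lemma finishes the proof. ∎

## 5. Proof of Theorem 3

**(a)** We construct open sets $U_1=\mathbb T^d\supset U_2\supset\cdots\supset E$. Given $U_n$, let
$$\delta_n(x)=\min\big(1,\operatorname{dist}(x,\mathbb T^d\setminus U_n)\big),$$
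with $\delta_1\equiv1$. Each set $E\cap\{2^{-m-1}<\delta_n\le2^{-m}\}$ is $\mathcal H^{d-1}$-null. So we can cover $E$ by countably many open balls $B(x_l,r_l)$, with $x_l\in E$ and
$$\sum_l\big(r_l/\delta_n(x_l)\big)^{d-1}\le4^{-dn}.$$
Let $U_{n+1}$ be their union. Then $r_l\le\delta_n(x_l)/4$, so $U_{n+1}\subset U_n$. Also $|U_{n+1}|+\operatorname{Per}(U_{n+1})\lesssim4^{-dn}$.

Let $x\in E$. If $B(x_l,r_l)$ meets $B(x,\delta_n(x))$, then $\delta_n(x_l)\le3\delta_n(x)$, because $\delta_n$ is $1$-Lipschitz. Hence
$$|U_{n+1}\cap B(x,\delta_n(x))|\lesssim4^{-dn}\delta_n(x)^d. \tag{19}$$

The series $f=\sum_n(-1)^{n+1}\mathbf 1_{U_n}$ converges in $BV$. Its sum is the indicator of $A=\bigcup_{n\text{ odd}}(U_n\setminus U_{n+1})$. Put $s_n=(\delta_n(x)/n)^2$. The mass of $p_{s_n}$ outside $B(0,\delta_n(x))$ tends to $0$, and $p_{s_n}\lesssim n^d\delta_n(x)^{-d}$. By (19), $p_{s_n}*f(x)$ tends to $1$ along odd $n$ and to $0$ along even $n$. But
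$$p_s*f(x)=\int_0^\infty S_Rf(x)\,2sR\,e^{-sR^2}\,dR ,$$
so convergence of $S_Rf(x)$ would imply convergence of $p_s*f(x)$ as $s\to0$. Therefore $S_Rf(x)$ diverges.

**(b)** We adapt Bochner's argument for Riesz means at the critical index; see [17, Chapter VII]. It suffices to treat $d=3$, since a function of three variables has the same spherical sums when viewed on $\mathbb T^d$. Let $\mathcal D_R(x)=\sum_{|n|\le R}e^{in\cdot x}$. We first show that, for almost every $x$,
$$T^{-1}\sup_{R\le2T}|\mathcal D_R(x)|\longrightarrow\infty\qquad(T\to\infty). \tag{20}$$

For almost every $x$, the numbers $r_l=|x+2\pi l|$, $l\in\mathbb Z^3$, are linearly independent over $\mathbb Q$. Indeed, a nontrivial finite combination of them is real analytic on the connected set $\mathbb R^3\setminus2\pi\mathbb Z^3$. It is not identically zero, because it fails to be differentiable at some lattice point. Fix such an $x$.

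Take $0\le\psi\in C_c^\infty(1,2)$ with $\int\psi=1$, and put $c_0=2\pi\int s\psi(s)\,ds$. For real $\tau$, Poisson summation gives
$$\frac1T\int\psi(s)\mathcal D_{Ts}(x)e^{i\tau Ts}ds=4\pi\sum_l\int\psi(s)e^{i\tau Ts}\Big(\frac{\sin Tsr_l}{Tr_l^3}-\frac{s\cos Tsr_l}{r_l^2}\Big)ds .$$
The formula is valid because the multiplier lies in $C_c^\infty$ after integration in $s$. Integrating by parts in $s$, we see that as $T\to\infty$ the right side tends to $-c_0r_l^{-2}$ if $|\tau|=r_l$ for some $l$, and to $0$ otherwise.

For a finite set $\Lambda\subset\mathbb Z^3$ let $\Pi(R)=\prod_{l\in\Lambda}(1-\cos r_lR)\ge0$. Expanding the product and using linear independence, we find
$$\int\psi(s)\Pi(Ts)\,ds\to1,\qquad\frac1T\int\psi(s)\mathcal D_{Ts}(x)\Pi(Ts)\,ds\to c_0\sum_{l\in\Lambda}r_l^{-2}.$$
Since $\sum_{l\in\mathbb Z^3}r_l^{-2}=\infty$, this proves (20).

The functions $g_T=T^{-1}\sum_n\varphi(n/4T)e^{in\cdot x}$, $T\ge1$, are bounded in $W^{1,1}(\mathbb T^3)$, and $S_Rg_T=\mathcal D_R/T$ for $R\le2T$. Suppose that $S_*f<\infty$ almost everywhere for every $f\in W^{1,1}$. Banach's continuity principle would then give $\sup_T|\{S_*g_T>y\}|\to0$ as $y\to\infty$. This contradicts (20). ∎

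## References

1. L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.
2. L. Brandolini, L. Colzani, Localization and convergence of eigenfunction expansions, *J. Fourier Anal. Appl.* 5 (1999), 431–447.
3. A. Carbery, F. Soria, Almost-everywhere convergence of Fourier integrals for functions in Sobolev spaces, and an $L^2$-localisation principle, *Rev. Mat. Iberoamericana* 4 (1988).
4. A. Carbery, F. Soria, A. Vargas, Localisation and weighted inequalities for spherical Fourier means, *J. Anal. Math.* 103 (2007).
5. L. Colzani, Fourier expansions of functions with bounded variation of several variables, *Trans. Amer. Math. Soc.* 358 (2006), 5501–5521.
6. L. Colzani, G. Gigante, A. Vargas, Localization for Riesz means of Fourier expansions, *Trans. Amer. Math. Soc.* 366 (2014), 6229–6245.
7. L. Colzani, S. Volpi, Pointwise convergence of Bochner–Riesz means in Sobolev spaces, in *Trends in Harmonic Analysis*, Springer, 2013, 135–146.
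8. P. G. Lejeune Dirichlet, Sur la convergence des séries trigonométriques qui servent à représenter une fonction arbitraire entre des limites données, *J. Reine Angew. Math.* 4 (1829), 157–169.
9. X. Du, R. Zhang, Sharp $L^2$ estimates of the Schrödinger maximal function in higher dimensions, *Ann. of Math.* 189 (2019); arXiv:1805.02775.
10. U. Goginava, A. Sahakian, Convergence and summability of multiple Fourier series and generalized variation, arXiv:1404.6192.
11. C. Jordan, Sur la série de Fourier, *C. R. Acad. Sci. Paris* 92 (1881), 228–230.
12. S. Kuratsubo, E. Nakai, Multiple Fourier series and lattice point problems, arXiv:2011.06178.
13. P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge, 1995.
14. E. Montini, On the capacity of sets of divergence associated with the spherical partial integral operator, *Trans. Amer. Math. Soc.* 355 (2003), 1415–1441.
15. M. Pinsky, N. Stanton, P. Trapa, Fourier series of radial functions in several variables, *J. Funct. Anal.* 116 (1993), 111–132.
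16. M. Pinsky, M. Taylor, Pointwise Fourier inversion: a wave equation approach, *J. Fourier Anal. Appl.* 3 (1997), 647–703.
17. E. M. Stein, G. Weiss, *Introduction to Fourier Analysis on Euclidean Spaces*, Princeton, 1971.
18. M. Taylor, The Dirichlet–Jordan test and multidimensional extensions, *Proc. Amer. Math. Soc.* 129 (2001), 1031–1035.
19. D. Waterman, On convergence of Fourier series of functions of generalized bounded variation, *Studia Math.* 44 (1972).
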